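\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dcb}{d_{\mathrm{cb}}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\qand}{\quad\text{and}\quad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Large Perturbations]{Large Perturbations of von Neumann Algebras and C*-algebras}
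\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be von Neumann algebras on separable Hilbert space whose Kadison--Kastler distance is less than 1.
If one of them is injective, or if both lie in a finite von Neumann algebra, then they are unitarily equivalent.
The same conclusion holds for every type II factor, and for every separable unital nuclear C*-algebra, when the complete distance is less than 1.
No two algebras are more than 1 apart, so these results are sharp.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Kadison and Kastler \cite{KK} proved that sufficiently close von Neumann algebras have the same type, and conjectured that they are unitarily equivalent.
The injective case is due to Christensen \cite{Chr1} and Raeburn and Taylor \cite{RT}.
By \cite{Chr3}, a distance below $\frac1{101}$ suffices if one algebra is injective, and below $\frac18$ if both are.
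Christensen \cite{Chr2} also treated close subalgebras of a finite von Neumann algebra.
Christensen, Sinclair, Smith, White and Winter \cite{CSSWW} settled the case of separable nuclear C*-algebras, obtaining isomorphism below $\frac1{420000}$ and unitary equivalence below $10^{-11}$.
The first non-amenable factors satisfying the conjecture were found by Cameron et al \cite{CCSSWW}.
A recent preprint of OpenAI \cite{OA1} proves the conjecture for all von Neumann algebras, below a small universal threshold.

All of these arguments correct a small error.
Davidson \cite{Dav} discovered that for nest algebras the error need not be small: any distance less than the maximal value 1 forces similarity.
We show that the same phenomenon occurs in the self-adjoint setting where the problem was first posed.

Any two von Neumann algebras at distance less than 1 have the same type decomposition (Theorem~\ref{T:type}).
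They are unitarily equivalent if one is injective, or if both lie in a finite von Neumann algebra (Theorem~\ref{T:inj}).
For the complete distance, which also compares matrices over the algebras, the bound 1 gives unitary equivalence for all type II factors, amenable or not (Theorem~\ref{T:II}).
It also does so for all separable unital nuclear C*-algebras, and for these an ordinary distance below $1/\sqrt2$ is enough (Theorem~\ref{T:nuc}).
For example, two non-isomorphic injective factors are exactly distance 1 apart, however they are placed on a Hilbert space.

The starting point is that at distance less than 1, each projection in one algebra makes an angle less than $\pi/4$ with a projection in the other.
The choice is unique up to homotopy, and homotopies take the place of small estimates.
Two further ingredients handle the ordinary distance and the non-amenable case.
Section~\ref{S:irr} shows that matrix estimates are automatic in irreducible representations, modulo the compacts.
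Proposition~\ref{P:sandwich} moves nuclear subalgebras of $M$ and $M'$ into $N$ and $N'$ with a single unitary.

Several ideas are borrowed.
Correcting the Stinespring projection of an expectation comes from \cite{Chr1}, and averaging with a trace from \cite{Chr2}.
Section~\ref{S:II} follows the plan used for finite factors in \cite{OA1}: construct a cocycle over an amenable space, then use ergodicity on two copies of that space to produce a Jordan map.
Our ergodic argument is a case of the relative isometric ergodicity of Bader and Furman \cite{BF}.
Section~\ref{S:nuc} uses Elliott's intertwining, the reindexing device found in \cite{Gabe}, and a variant of the Kaplansky density argument of \cite{CSSWW}.

\medskip
All algebras and homomorphisms are unital unless they are visibly ideals or corners, and subalgebras share the unit $I$.
The space $H$ is separable, but auxiliary Hilbert spaces need not be.
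Write $b_1(A)$ for the unit ball of $A$. As in \cite{Dav}, let
\[
 d(A,B)=\max\Big\{\sup_{a\in b_1(A)}\dist(a,B),\ \sup_{b\in b_1(B)}\dist(b,A)\Big\},
\]
and let $\dcb(A,B)=\sup_n d(\bM_n(A),\bM_n(B))$.
The Hausdorff distance between the unit balls lies between $d$ and 1, so our theorems hold for it too.
Neither $d$ nor $\dcb$ increases when we apply a representation of a containing C*-algebra, or pass to weak closures or biduals.
We use Arveson's distance formula in the form \cite[Proposition 2.1]{Chr2}
\begin{equation}\label{E:dist}
 \dist(s,A')=\tfrac12\,\big\|\,[s,\,\cdot\,]|_A\big\|_{\mathrm{cb}} .
\end{equation}
It implies that $\dcb$ does not increase on taking commutants, or on tensoring von Neumann algebras with $\B(L)$; see \cite[\S2]{CCSSWW}.

There are two standard ways to average.
An injective von Neumann algebra $R$ with separable predual is hyperfinite \cite{Connes}, \cite[Chapter XVI]{Tak}.
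So in any normal representation there is an expectation onto $R'$ which is a pointwise weak limit of convex combinations of maps $\Ad u$ with $u\in R$.
We call this \emph{averaging over $R$}.
If $D$ is nuclear, Haagerup's approximate diagonal \cite{Haag} provides, for each finite $F\subset D$ and $\ep>0$, finitely many $x_i\in D$ with
\begin{equation}\label{E:diag}
 \sum x_ix_i^*=I \qand \Big\|\sum dx_i\otimes x_i^*-x_i\otimes x_i^*d\Big\|<\ep \quad\text{for } d\in F,
\end{equation}
in the projective tensor norm. See \cite{BO} for other basic facts on nuclearity.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Projections}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $0<\alpha<\frac\pi2$, which may be arbitrarily close to $\frac\pi2$, and set
\[
 \gamma=\sin\alpha,\qquad c=\cos\alpha \qand \kappa=\cos^2\tfrac\alpha2=\tfrac{1+c}2>\tfrac12 .
\]
For a projection $e$, let $s_e=2e-I$.
Call projections $e$ and $f$ \emph{partners} if $\|e-f\|\le\sin\frac\alpha2$.
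As $\re(s_es_f)=I-2(e-f)^2$, this is the same as $\re(s_es_f)\ge c$. It implies
\begin{equation}\label{E:partner}
 fef\ge\kappa f \qand f^\perp ef^\perp\le(1-\kappa)f^\perp .
\end{equation}
Recall that $\|e-f\|=\max\{\|e^\perp f\|,\|f^\perp e\|\}$.
By the triangle inequality for angles between vectors, two partners of the same projection are at distance at most $\gamma<1$.

\begin{lem}\label{L:sign}
Let $e$ be a projection and $b=b^*$.
Suppose that $\|s_e-b\|\le\gamma$, or that $\|b\|\le1$ and $\re(s_eb)\ge c$.
Then $b$ is invertible, and its positive spectral projection $f$ is a partner of $e$.
\end{lem}

\begin{proof}
In both cases $\omega(s_eb)$ is non-zero with argument in $[-\alpha,\alpha]$ for every state $\omega$.
So $b$ is invertible, and $s_eb=u|b|$ for the unitary $u=s_es_f$.
If $\lambda$ is in the spectrum of $u$, choose $\omega$ with $\omega(u)=\lambda$.
Then $\omega(s_eb)=\lambda\,\omega(|b|)$, whence $\re\lambda\ge c$. Thus $\re u\ge c$.
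\end{proof}

\begin{cor}\label{C:partners}
Let $A,B\subset C$ be C*-algebras.
\begin{enumerate}
\item If $d(A,B)<\gamma$, every projection in $A$ has a partner in $B$.
\item If $\dcb(A,B)<\gamma$ and $\pi$ is a representation of $C$, every projection in $\pi(A)'$ has a partner in $\pi(B)'$.
\item Let $D$ be a nuclear subalgebra of a von Neumann algebra $R$. If a projection $e\in D'$ has a partner in $R$, it has one in $R\cap D'$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) and (2), approximate $s_e$ by a self-adjoint element.
For (3), let $f\in R$ be a partner. Apply the lemma to a weak cluster point of the averages $\sum x_is_fx_i^*$ given by \eqref{E:diag}.
\end{proof}

\begin{lem}\label{L:path}
Let $e_t$, $0\le t\le1$, be a norm continuous path of projections, each of which has a partner in a C*-algebra $B$.
Then any partners $f_0,f_1\in B$ of $e_0,e_1$ are homotopic, and so unitarily equivalent, in $B$.
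\end{lem}

\begin{proof}
The self-adjoint $b\in B$ for which $\re(s_{e_t}b)$ is positive and invertible form a non-empty convex set of invertible elements.
Each $b$ belongs to this set for an open set of $t$.
A partition of unity gives a continuous selection $b_t$ with $b_0=s_{f_0}$ and $b_1=s_{f_1}$.
Take positive spectral projections.
\end{proof}

\begin{lem}\label{L:product}
If $e_i$ and $f_i$ are partners for $i=1,2$, $e_1e_2=e_2e_1$ and $f_1f_2=f_2f_1$, then $\|e_1e_2-f_1f_2\|^2\le1-c$.
\end{lem}

\begin{proof}
Since $(f_1f_2)^\perp\le f_1^\perp+f_2^\perp$, a unit vector $\xi$ in the range of $e_1e_2$ satisfies $\|(f_1f_2)^\perp\xi\|^2\le2(1-\kappa)=1-c$.
Now use symmetry.
\end{proof}

\begin{lem}\label{L:order}
Let $e_1\le e_2$ have partners $f_1,f_2$ in a von Neumann algebra $N$.
Then $f_1f_2f_1\ge c^2f_1$. Moreover $f_1$ is equivalent in $N$ to a subprojection of $f_2$, which is proper if $e_1\ne e_2$.
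\end{lem}

\begin{proof}
A vector in the range of $f_1$ is within angle $\frac\alpha2$ of the range of $e_2$, and so within angle $\alpha$ of the range of $f_2$.
This is the inequality, and it shows that $f_1$ is equivalent to the range projection of $f_2f_1$.
If that projection is $f_2$, then also $f_2f_1f_2\ge c^2f_2$, and $\|f_1-f_2\|\le\sin\alpha$.
Halving the angles in the model of Halmos \cite{Halmos} gives a common partner $g$ of $f_1$ and $f_2$.
Then $\|g-e_i\|<1$ for $i=1,2$.
So $g$ is injective on the range of $e_2$, and maps the range of $e_1$ onto the range of $g$.
Hence $e_1=e_2$, as in \cite[Corollary 2.3]{Dav}.
\end{proof}

For a projection $e$ in a von Neumann algebra, let $\ell(e)\in\{0,1,\dots,\infty\}$ be the supremum of the sizes of finite orthogonal families of non-zero subprojections of $e$.

\begin{thm}\label{T:type}
Let $M$ and $N$ be von Neumann algebras on any Hilbert space with $d(M,N)<\gamma$. Let $e\in M$ and $f\in N$ be partners.
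\begin{enumerate}
\item A central projection $y\in M$ has a unique partner $y^\sharp\in N$.
There is a unitary in $(M\cup N)''$ carrying the centre of $M$ onto the centre of $N$, and each $y$ to $y^\sharp$.
\item $e\le y$ if and only if $f\le y^\sharp$. Also $\ell(ey)=\ell(fy^\sharp)$.
\item $e$ is abelian, or finite, if and only if $f$ is.
\item The map $\sharp$ matches the summands of types $\mathrm I_n$ $(n<\infty)$, $\mathrm I_\infty$, $\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $z\in N$ be a partner of $y$, and let $v\in N$ be unitary.
By Lemma~\ref{L:path}, a partner of $vzv^*$ in $M$ is unitarily equivalent to $y$, and so equals $y$.
Thus $\|vzv^*-z\|<1$ for all $v$.
If $z$ were not central, some $v$ would move a non-zero subprojection of $z$ under $z^\perp$.
So $z$ is central. It is unique, because distinct commuting projections are distance 1 apart.

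If $e\le y$, then $fy^\sharp f\ge c^2f$ by Lemma~\ref{L:order}, so $f\le y^\sharp$.
By symmetry the converse holds, and $\sharp$ is a Boolean isomorphism.
It induces an isomorphism $s\mapsto s^\sharp$ of the abelian groups of central symmetries.
An invariant mean $T$ of the operators $s^\sharp s$ satisfies $\re T\ge c$ and $s^\sharp T=Ts$.
The unitary part of $T$ proves (1).

We show by induction that $\ell(e)\ge k$ implies $\ell(f)\ge k$.
Choose $e_1<e$ with $\ell(e_1)\ge k-1$.
A partner $f_1$ has $\ell(f_1)\ge k-1$ and is equivalent to a proper subprojection of $f$, as required.
So $\ell(e)=\ell(f)$.
A partner of $ey$ lies under $y^\sharp$ and is subequivalent to $f$, hence to $fy^\sharp$.
Thus $\ell(ey)\le\ell(fy^\sharp)$, and (2) follows by symmetry.

Apply (1) and (2) to $M^{**}$ and $N^{**}$.
Their type I factor summands correspond.
This gives a bijection $\pi\mapsto\pi^\sharp$ between the classes of irreducible representations of the C*-algebras $M$ and $N$, with $\rank\pi(e)=\rank\pi^\sharp(f)$ in $\{0,1,\dots,\infty\}$.
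Now $e$ is abelian exactly when all these ranks are at most 1.
Likewise $My$ has type $\mathrm I_n$ exactly when every $\pi(y)$ has rank $0$ or $n$.

If $f$ is infinite, it dominates unitarily equivalent projections $f_1<f_2$.
Their partners $e_1,e_2$ are equivalent by Lemma~\ref{L:path}.
By Lemma~\ref{L:order}, $e_2$ is infinite and subequivalent to $e$.
This proves (3). Central supports correspond by (2), so (4) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Irreducible representations}\label{S:irr}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The usual passage from $d$ to $\dcb$ loses a constant factor, which we cannot afford.
The next result loses nothing.

\begin{prop}\label{P:irr}
Let $A,B\subset C$ be C*-algebras with $d(A,B)<\gamma$.
Let $\Phi:C\to\B(K')$ be a completely positive extension of an irreducible representation of $B$.
Then for every unitary $U\in\bM_n(A)$,
\[
 \Phi(U)^*\Phi(U)\ge c^2 \quad\text{modulo the compact operators.}
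\]
\end{prop}

\begin{proof}
We may suppose that $K'$ is infinite dimensional. Extend $\Phi$ normally to $C^{**}$, and identify $\B(K')$ with a summand of $B^{**}$.
By Theorem~\ref{T:type}, the corresponding summand of $A^{**}$ has the form $\B(K)$.
Projections in either summand have partners of the same rank in the other.
If $e\in\B(K)$ and $f\in\B(K')$ are partners, then \eqref{E:partner} gives $f\Phi(e)f\ge\kappa f$ and $f^\perp\Phi(e)f^\perp\le1-\kappa$.
So the essential norm satisfies
\begin{equation}\label{E:ess}
 \begin{aligned}
 \|\Phi(e)\|_{\mathrm{ess}}&\le1-\kappa &&\text{if }\rank e<\infty,\\
 \|\Phi(e)\|_{\mathrm{ess}}&\ge\kappa &&\text{if }\rank e=\infty .
 \end{aligned}
\end{equation}

Write $\Phi(x)=\sum_{j\in J}T_j^*xT_j$ for $x\in\B(K)$.
For $l\in L=\ell^2(J)$, let $T_l=\sum l_jT_j$.
For $\xi\in K'$, define $X_\xi:L\to K$ by $X_\xi l=T_l\xi$.
Then $\|X_\xi\|_2\le\|\xi\|$ and $\ip{\Phi(x)\xi,\xi}=\Tr(X_\xi^*xX_\xi)$.
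Taking $x$ to be a rank one partner of the projection onto $\mathbb C\xi$, we get
\begin{equation}\label{E:big}
 \|X_\xi\|^2\ge\kappa\|\xi\|^2 .
\end{equation}
For a state $\omega$ on $\B(K')$ which annihilates the compacts, define positive operators $h_\omega$ on $L$ and $g_\omega$ on $K$ by
\[
 \ip{h_\omega l,l}=\omega(T_l^*T_l) \qand \ip{g_\omega k,k}=\omega(\Phi(kk^*)) .
\]
Both have trace at most 1, and $\|g_\omega\|\le1-\kappa$ by \eqref{E:ess}.

We claim that $\|h_\omega\|\ge\kappa$.
By Glimm's lemma, $\omega$ is the limit of the vector states of a weakly null net of unit vectors $\xi$.
Along this net, for finite rank projections $P$ on $K$ and $Q$ on $L$,
\begin{equation}\label{E:limits}
 \|PX_\xi Q\|\to0,\quad \|X_\xi Q\|^2\to\|Qh_\omega Q\|,\quad \|PX_\xi\|^2\to\|Pg_\omega P\| .
\end{equation}
Fix $\delta>0$ and $m\ge1$.
Choose $P_0,Q_0$ so that $P_0^\perp g_\omega P_0^\perp$ and $Q_0^\perp h_\omega Q_0^\perp$ have norm less than $\delta^2$.
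For $j=1,\dots,m$ in turn, choose $\xi_j$ far out in the net and put $X_j=X_{\xi_j}$.
Then choose finite rank $P_j\ge P_{j-1}$ and $Q_j\ge Q_{j-1}$ with $P_jX_jQ_j$ close to $X_j$.
Let $E_j=P_j-P_{j-1}$ and $F_j=Q_j-Q_{j-1}$.
Up to errors which we can make arbitrarily small, the $\xi_j$ are orthonormal and
\begin{align*}
 X_j={}&E_jX_jQ_0+P_0X_jF_j\\
 &+E_jX_j(Q_{j-1}-Q_0)+(P_{j-1}-P_0)X_jF_j+E_jX_jF_j .
\end{align*}
Sum each of the five terms over $j$ and divide by $\sqrt m$.
The $E_j$ are orthogonal, as are the $F_j$.
So by \eqref{E:limits}, the five norms are at most
\[
 \|h_\omega\|^{1/2},\quad \|g_\omega\|^{1/2},\quad \delta,\quad \delta \qand m^{-1/2},
\]
up to arbitrarily small errors.
The first two sums have orthogonal domains and orthogonal ranges.
Applying \eqref{E:big} to $m^{-1/2}\sum\xi_j$ therefore gives
\[
 \kappa^{1/2}\le\max\{\|h_\omega\|,\|g_\omega\|\}^{1/2}+2\delta+m^{-1/2}.
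\]
Since $\|g_\omega\|\le1-\kappa<\kappa$, the claim follows.

Let $\frac12<\kappa'<\kappa$.
The states $\omega$ form a compact convex set, and $\Tr(h_\omega a)$ is continuous and affine in $\omega$ when $a$ has finite rank.
By the minimax theorem, there is a finite rank $a\ge0$ of trace 1 with $\Tr(h_\omega a)\ge\kappa'$ for all $\omega$.
Its largest eigenvalue $\lambda$ exceeds $\frac12$. Let $l$ be a unit eigenvector, and let $t=\ip{h_\omega l,l}$.
Then
\[
 \kappa'\le\lambda t+(1-\lambda)(1-t)=\tfrac12+(2\lambda-1)(t-\tfrac12),
\]
so $t\ge\kappa'$.
Thus $T=T_l$ satisfies $T^*T\ge\kappa'$ modulo the compacts.

Let $\pi:A^{**}\to\B(K)$ be the projection onto the summand.
The map $\Psi=\Phi-T^*\pi(\cdot)T$ is completely positive on $A^{**}$, and $\|\Psi(I)\|_{\mathrm{ess}}\le1-\kappa'$.
The projection $e$ onto $\ker T^*$ has $\Phi(e)=\Psi(e)$, so it has finite rank by \eqref{E:ess}.
Hence $T$ is Fredholm.
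Modulo the compacts, $T^*\pi(U)T$ is therefore bounded below by $\kappa'$, while $\Psi(U)$ has norm at most $1-\kappa'$.
So $\Phi(U)$ is essentially bounded below by $2\kappa'-1$. Let $\kappa'$ increase to $\kappa$.
\end{proof}

A von Neumann algebra is \emph{continuous} if it has no type I summand.

\begin{cor}\label{C:complete}
Let $M,N\subset P$ be von Neumann algebras with $d(M,N)<\gamma$, and let $E:P\to N$ be a conditional expectation.
If $Nz$ is a continuous summand, then $E(U)^*E(U)z\ge c^2z$ for all unitaries $U\in\bM_n(M)$.
\end{cor}

\begin{proof}
Let $\sigma$ be an irreducible representation of $Nz$.
If its range contained a non-zero compact operator, some projection in $Nz$ would have an image of finite non-zero rank.
This is impossible, since projections can be halved repeatedly.
So the inequality of Proposition~\ref{P:irr} for $\sigma(E(\cdot)z)$ holds exactly, for every $\sigma$.
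\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distance between injective von Neumann algebras}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Recall the method of continuity: in a norm continuous path of operators which are uniformly bounded below, if one is surjective then all are.

\begin{lem}\label{L:bij}
Let $M,N\subset P$ be von Neumann algebras on any Hilbert space with $d(M,N)<\gamma$, and let $E:P\to N$ be a conditional expectation.
If $y\in M$ is a central projection and $z=y^\sharp$, then $x\mapsto E(x)z$ is a bijection of $My$ onto $Nz$.
\end{lem}

\begin{proof}
For $b\in N$, there is an $a\in M$ with $\|E(a)-b\|\le\|a-b\|\le\gamma\|b\|$. Iterating gives $E(M)=N$.
Define positive maps from $M$ to $N$ by
\[
 E_0(x)=E(xy)z+E(xy^\perp)z^\perp \qand E_t=(1-t)E_0+tE .
\]
Let $x=x^*\in M$ have norm 1, and let $0<\ep<1$.
After a change of sign, there is a non-zero projection $e$ under $y$ or $y^\perp$ with $x\ge(1-\ep)e-e^\perp$.
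A partner $f$ lies under $z$ or $z^\perp$ respectively. So
\[
 fE_t(e)f=E(fef)\ge\kappa f \qand fE_t(e^\perp)f\le E(fe^\perp f)\le(1-\kappa)f .
\]
Hence $\|E_t(x)\|\ge c-\ep$.
By the method of continuity on the self-adjoint parts, $E_0$ is bijective.
\end{proof}

Weak limits of invertible operators need not be invertible. The next lemma shows that certain averages are.

\begin{lem}\label{L:gap}
Let $R$ be a continuous or properly infinite von Neumann algebra.
Let $S$ be a self-adjoint contraction such that $\|eS\xi\|\ge c\|\xi\|$ whenever $e\in R$ is a projection and $e\xi=\xi$.
If $\bar S\in R'$ lies in the weakly closed convex hull of $\{u^*Su: u\in R\text{ unitary}\}$, then $|\bar S|\ge c$.
\end{lem}

\begin{proof}
Suppose that the spectral projection of $|\bar S|$ for $[0,c']$ is non-zero, where $c'<c$.
Let $n$ be large, let $\delta=\sqrt{2/n}$, and let $(e_{ij})$ be unital $n\times n$ matrix units in $R$.
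There is a unit vector $\xi=e_{11}\xi$ with $\|\bar S\xi\|\le c'$.
Choose a convex combination $\sum\mu_ku_k^*Su_k$ strongly close to $\bar S$, and list the operators $(\mu_k/n)^{1/2}u_ke_{j1}$ as $a_1,a_2,\dots$. Then
\[
 \sum a_i^*a_i=e_{11},\quad \sum a_ia_i^*=\tfrac1nI \qand \Big\|\sum a_i^*Sa_i\xi\Big\|\le c'+\delta .
\]
Let $X=\sum\zeta_ia_i$, where the $\zeta_i$ are independent and uniform on the unit circle. For any contraction $Y$,
\[
 \mathbb E\,\Big\|X^*YX\xi-\sum a_i^*Ya_i\xi\Big\|^2=\sum_{i\ne j}\|a_i^*Ya_j\xi\|^2\le\frac1n .
\]
Using $Y=I$ and $Y=S$, we find $X\in R$ with $\|X^*X\xi-\xi\|\le\delta$ and $\|X^*SX\xi\|\le c'+2\delta$.

Write $X=v|X|$, and let $k$ be the spectral projection of $|X|$ for $[1-\sqrt\delta,\infty)$.
Put $e=vkv^*$ and $\eta=vk\xi$.
Since $\|\,|X|\xi-\xi\|\le\delta$, we have $\|k^\perp\xi\|\le\sqrt\delta$ and $\|\eta-X\xi\|\le\delta+\sqrt\delta$.
Also $(1-\sqrt\delta)^2e\le XX^*$. Therefore
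\[
 c(1-\sqrt\delta)\le\|eS\eta\|\le\frac{c'+2\delta}{1-\sqrt\delta}+\delta+\sqrt\delta .
\]
This is false for large $n$.
\end{proof}

The hypothesis on $S$ arises as follows.
Suppose that $d(R,R_1)<\gamma$ and that $p\in R_1'$ is a projection.
For a projection $e\in R$ we have $\|p^\perp s_ep\|\le\gamma$, so $\|[e,s_p]\|\le\gamma$.
As $s_p$ is unitary, $\|es_p\xi\|\ge c\|\xi\|$ when $e\xi=\xi$.
So the hypothesis holds for $s_p$, and for its compression to any central summand of $R$.

\begin{prop}\label{P:main}
Let $M,N\subset P\subset\B(H)$ be von Neumann algebras with $d(M,N)<\gamma$. Suppose that either
\begin{enumerate}
\item[(a)] $N$ is injective and $P=\B(H)$, or
\item[(b)] $P$ is finite.
\end{enumerate}
Let $My$ and $Nz$ be the continuous parts.
Then there is a $v\in P$ with $v^*v=y$, $vv^*=z$ and $vMv^*=Nz$.
If \textup{(a)} holds and $\dcb(M,N)<\gamma$, the same is true with $y=z=I$.
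\end{prop}

\begin{proof}
In each case $z=y^\sharp$, and there is a conditional expectation $E:P\to N$.
Let $E(x)z=J^*\pi(x)J$ be the minimal Stinespring dilation, where $J:zH\to\hat H$ is an isometry.
Then $\pi(b)J=Jb$ for $b\in N$, so $p=JJ^*$ commutes with $\pi(N)$.
By commutant lifting \cite[Theorem 1.3.1]{Arv}, there is a normal representation $\rho$ of $N'$, commuting with $\pi(P)$, such that $\rho(b)J=Jb$ for $b\in N'$.

For every unitary $U\in\bM_n(M)$, we have $\|p^\perp\pi(U)p\|\le\gamma$.
This is Corollary~\ref{C:complete} for the continuous part, and it is immediate when $\dcb(M,N)<\gamma$.
By the Russo--Dye theorem, \eqref{E:dist} and Lemma~\ref{L:sign}, $p$ has a partner $q_0\in\pi(M)'$.

On $H\oplus\hat H$, let $\tilde\pi=\id\oplus\pi$ and $\tilde\rho=\id\oplus\rho$.
For $0\le\lambda\le1$, let $r_\lambda$ be the projection onto
\[
 \{\sqrt{1-\lambda}\,\xi\oplus\sqrt\lambda\,J\xi:\xi\in zH\}.
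\]
It commutes with $\tilde\pi(N)$ and $\tilde\rho(N')$, and $r_0=z\oplus0$, $r_1=0\oplus p$.

In case (b), the algebra $\tilde\rho(P')'$ has $P\oplus0$ as a corner with full central support.
So it has a faithful normal semifinite trace which is finite on each $r_\lambda$.
Let $\bar r_\lambda$ be the orthogonal projection of $r_\lambda$, in $L^2$ of this trace, onto the vectors fixed under conjugation by the unitaries of $\tilde\pi(M)$.
Then $\bar r_\lambda$ commutes with $\tilde\pi(M)$ and lies in the weakly closed convex hull of the orbit of $r_\lambda$.
It is norm continuous in $\lambda$, since the $r_\lambda$ span a finite dimensional space.

\smallskip\noindent\emph{The isomorphism.}
There is a self-adjoint contraction $b$ on $\hat H$, commuting with $\pi(M)$ and $\rho(N')$, such that $\re(s_{q_0}b)\ge c$.
In case (a), average $s_{q_0}$ over $\rho(N')$ and apply Lemma~\ref{L:sign}. This lets us assume that $q_0$ commutes with $\rho(N')$, and we take $b=s_{q_0}$.
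In case (b), take the restriction of $2\bar r_1-I$ to $\hat H$.

Let $p_t$ be the positive spectral projection of $(1-t)s_p+tb$.
By Lemma~\ref{L:sign}, this is a path in $\rho(N')'$ of partners of $q_0$. It runs from $p$ to a projection $q\in\pi(M)'$.
Choose a continuous path of isometries $J_t:zH\to\hat H$ intertwining the actions of $N'$, with $J_0=J$ and $J_tJ_t^*=p_t$.
Then $\chi_t=J_t^*\pi(\cdot)J_t$ maps $M$ into $Nz$, and $\theta=\chi_1$ is a $*$-homomorphism.

The representation $\pi(\cdot)q_0$ is faithful on $My$.
Indeed, for a non-zero projection $e\le y$, compression to a partner shows that $\|\chi_0(e)\|\ge\kappa$, whereas $\pi(e)q_0=0$ would give $\|\chi_0(e)\|\le1-\kappa$.
Similarly $\pi(y^\perp)q_0=0$, because $\chi_0(y^\perp)=E(zy^\perp z)\le1-\kappa$.
Splitting $\pi(x)=\pi(x)q_0+\pi(x)q_0^\perp$ now gives
\[
 \|\chi_t(x)\|\ge\kappa\|x\|-(1-\kappa)\|x\|=c\|x\| \quad\text{for } x\in My .
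\]
By Lemma~\ref{L:bij} and the method of continuity, $\theta$ is an isomorphism of $My$ onto $Nz$. In particular it is normal, and $\theta(y^\perp)=0$.

\smallskip\noindent\emph{The partial isometry.}
Let $R=\tilde\pi(M)''$, and let $g$ be the central support of $y\oplus0\in R'$, so that $Rg\cong My$.
As $\theta$ is a normal representation of $My$, we have $0\oplus q\le g$. The same holds for the equivalent projection $0\oplus q_0$.
In case (a), $Rg\cong Nz$ is injective, and we let $\bar S_\lambda$ be the average of $gs_{r_\lambda}g$ over $Rg$.
In case (b), let $\bar S_\lambda=(2\bar r_\lambda-I)g$.

This is a norm continuous path commuting with $R$ and $\tilde\rho(P')$.
If $k\in R'$ is a partner of $r_\lambda$, then
\begin{equation}\label{E:avg}
 \re(s_k\bar S_\lambda)\ge cg .
\end{equation}
Each $\bar S_\lambda$ is invertible on the range of $g$.
For the continuous part, this is Lemma~\ref{L:gap}.
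When $\dcb(M,N)<\gamma$, it follows from Corollary~\ref{C:partners}(2) and \eqref{E:avg}.

So the positive spectral projections $k_\lambda$ of $\bar S_\lambda$ form a continuous path.
By \eqref{E:avg}, $k_0$ is a partner of $y\oplus0$, and $k_1$ is a partner of $0\oplus q_0$.
Hence $\|k_1-0\oplus q\|<1$.
It follows that $y\oplus0$ and $0\oplus q$ are equivalent in the commutant of $\tilde\pi(M)\cup\tilde\rho(P')$.
Composing such an equivalence with $J_1^*$ gives a unitary $v:yH\to zH$ which commutes with $P'$ and implements $\theta$.
\end{proof}

\begin{thm}\label{T:inj}
Let $M$ and $N$ be von Neumann algebras on a separable Hilbert space with $d(M,N)<1$.
\begin{enumerate}
\item[(a)] If one of them is injective, then they are unitarily equivalent.
\item[(b)] If both lie in a finite von Neumann algebra $P$, then $uMu^*=N$ for a unitary $u\in P$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $\gamma>d(M,N)$. In case (a), let $N$ be the injective algebra and $P=\B(H)$.
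By Theorem~\ref{T:type} and Proposition~\ref{P:main}, it remains to match corresponding summands $My$ and $Ny^\sharp$ of type $\mathrm I_n$.

If $n<\infty$, use Theorem~\ref{T:type}(1) to make their centres equal, say to $Z$.
Each summand is then generated by $Z$ and a unital system of $n\times n$ matrix units in $Z'\cap yPy$.
Any two such systems in a von Neumann algebra are unitarily equivalent, by comparison theory.

Type $\mathrm I_\infty$ occurs only in case (a).
For a projection $p\in\bM_k(N')$, compress $s_p$ to $(yH)^k$ and average its entries over $My$.
The result is invertible by Lemma~\ref{L:gap}. Let $Q(p)\in\bM_k(M'y)$ be its positive spectral projection.
The map $Q$ is continuous, preserves direct sums, and sends $0$ to $0$.
If $w\le y$ is central, then as in \eqref{E:avg}, $Q(w^\sharp)$ is a partner of $w$. They commute, so they are equal.

Suppose that $N'w^\sharp$ contains a unital copy of $\bM_k$, with minimal projection $p$.
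Then $w^\sharp\oplus0\oplus\dots\oplus0$ is homotopic to $p\oplus\dots\oplus p$ in $\bM_k(N')$.
Applying $Q$ shows that $M'w$ contains a unital copy of $\bM_k$.
The converse holds by symmetry.
So $\sharp$ matches the type $\mathrm I_m$ summands of $M'y$ and $N'y^\sharp$ for $1\le m\le\infty$.
On these summands, both algebras have the form $Z\vt\B(\ell^2)\otimes I_m$ with $Z$ maximal abelian.
Isomorphic maximal abelian algebras are unitarily equivalent, and this completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distance between type II factors}\label{S:II}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Now there need be no expectation onto $M$ or $N$. We use expectations onto commutants of nuclear subalgebras instead.

\begin{lem}\label{L:dilate}
Let $M,N\subset\B(K)$ be von Neumann algebras with $\dcb(M,N)<\gamma$.
Let $D\subset M$ be a nuclear C*-algebra, and let $D_0\subset D\cap N$ be an abelian C*-algebra.
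There are commuting representations $\pi$ of $\B(K)$ and $\rho$ of $D$ on a space $\hat K$, isometries $V,W:K\to\hat K$ whose range projections are partners, and a $*$-homomorphism $\beta:D\to N$ fixing $D_0$, such that
\[
 \pi(a)V=Va,\quad \pi(b)W=Wb,\quad \rho(d)V=Vd,\quad \rho(d)W=W\beta(d)
\]
for $a\in M'$, $b\in N'$ and $d\in D$.
If a central projection $e$ of $D$ has a partner $f\in N\cap D_0'$, then $\beta(e)$ is equivalent to $f$ in $N\cap D_0'$.
\end{lem}

\begin{proof}
Let $(\pi,V)$ be the minimal dilation of an expectation of $\B(K)$ onto $D'$, and obtain $\rho$ by commutant lifting.
As $M'\subset D'$, the identities for $V$ hold.
By Corollary~\ref{C:partners}, $p=VV^*$ has a partner $q$ commuting with $\pi(N')$ and $\rho(D)$.

Let $R$ be the commutant of $(\id\oplus\pi)(N')\cup(\id\oplus\rho)(D_0)$.
The projections onto $\{\sqrt{1-\lambda}\,\xi\oplus\sqrt\lambda\,V\xi:\xi\in eK\}$ commute with $(\id\oplus\pi)(M')$ and $(\id\oplus\rho)(D_0)$.
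So they have partners in $R$, again by Corollary~\ref{C:partners}.
They form a path from $e\oplus0$ to $0\oplus\rho(e)p$.
By Lemma~\ref{L:path}, $f\oplus0$ is equivalent to $0\oplus\rho(e)q$ in $R$.
The case $e=f=I$ provides $W$, and we put $\beta=W^*\rho(\cdot)W$.
The general case gives the last assertion.
\end{proof}

\begin{prop}\label{P:sandwich}
In the setting of Lemma~\ref{L:dilate}, let $\tilde D\subset M'$ be nuclear and let $\tilde D_0\subset\tilde D\cap N'$ be abelian.
Then there is a unitary $T$ commuting with $D_0$ and $\tilde D_0$ such that
\[
 TDT^*\subset N \qand T\tilde DT^*\subset N' .
\]
The last assertion of the lemma holds for $\Ad T$ on $D$, and likewise on $\tilde D$ with $N'\cap\tilde D_0'$ in place of $N\cap D_0'$.
\end{prop}

\begin{proof}
Apply the lemma to obtain $\pi,\rho,V,W,\beta$.
Apply it again on $\hat K$, to the algebras $\pi(M')''$ and $\pi(N')''$ and the subalgebras $\pi(\tilde D)\supset\pi(\tilde D_0)$.
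This gives $\pi_2,\rho_2,V_2,W_2,\beta_2$.
The map $x\mapsto W^*xW$ is a homomorphism of $\pi(N')''$ onto $N'$ which is a left inverse of $\pi|_{N'}$.
So $\tilde\beta=W^*\beta_2(\pi(\cdot))W$ is a homomorphism of $\tilde D$ into $N'$. It fixes $\tilde D_0$ and has the required effect on central projections.

Consider the isometries $X=V_2V$ and $Y=W_2W$.
Since $\rho(D)$ commutes with the range of $\pi$, for $d\in D$ and $d'\in\tilde D$ we have
\begin{align*}
 \pi_2(\rho(d))X&=Xd, & \pi_2(\rho(d))Y&=Y\beta(d),\\
 \rho_2(\pi(d'))X&=Xd', & \rho_2(\pi(d'))Y&=Y\tilde\beta(d').
\end{align*}
Moreover $VV^*\in\pi(M')'$ and $WW^*\in\pi(N')'$. Hence
\[
 XX^*=\pi_2(VV^*)\,V_2V_2^* \qand YY^*=\pi_2(WW^*)\,W_2W_2^*
\]
are products of commuting projections.
By Lemma~\ref{L:product}, they are at distance less than 1.
So $Y^*X$ is invertible, and its unitary part $T$ implements both $\beta$ and $\tilde\beta$.
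\end{proof}

\begin{thm}\label{T:II}
Let $M$ be a factor of type $\mathrm{II}_1$ or $\mathrm{II}_\infty$ on a separable Hilbert space $H$.
If $N$ is a von Neumann algebra on $H$ with $\dcb(M,N)<1$, then $M$ and $N$ are unitarily equivalent.
\end{thm}

\begin{proof}
Choose $\gamma>\dcb(M,N)$. By Theorem~\ref{T:type}, $N$ is a factor of the same type as $M$, and $N'$ is of the same type as $M'$.
Choose non-zero finite projections $e\in M$ and $e'\in M'$.
Shrinking one of them, we may suppose that $P=eMe$ has coupling constant 1 on $ee'H$.
Identify this space with $L^2(P)$, and $e'M'e'$ with the algebra $P'$ of right multiplications $R_a$.
Take partners $f\in N$ and $f'\in N'$, and let $Q$ be $fNf$ acting on $ff'H$.

By Lemma~\ref{L:path}, the trace of a partner of a finite projection in $\bM_n(M)$ depends only on the trace of that projection.
The dependence is additive and positive, hence linear.
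So $\Tr I/\Tr e=\Tr I/\Tr f$, and likewise for $e'$ and $f'$.
These two ratios and the represented algebra $P$ determine $M$ up to unitary equivalence.
It therefore suffices to show that $P$ and $Q$ are unitarily equivalent.

\smallskip\noindent\emph{A field of unitaries.}
Let $G$ be a countable strongly dense set of unitaries in $P$, with a probability measure $\mu$ charging every point.
Let $X=G^{\mathbb N}$ with the product measure, and let $L=L^2(X)$.
Write $gx$ for the sequence $(g,x_1,x_2,\dots)$.
Define isometries $S_g$ of $L$ onto $L^2(gX)$ by $(S_g\phi)(gx)=\mu(g)^{-1/2}\phi(x)$.

We apply Proposition~\ref{P:sandwich} on $L\otimes H\otimes L$ to $\B(L)\vt M\otimes I$ and $\B(L)\vt N\otimes I$.
Let $D$ be generated by $e$ and the isometries $S_g\otimes(g^*+e^\perp)\otimes I$.
Let $\tilde D$ be generated by $e'$ and the isometries $I\otimes(R_g^*+e'^\perp)\otimes S_g$.
Each is a sum of one or two copies of the Cuntz algebra $\mathcal O_\infty$, and so is nuclear.
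Let $D_0$ and $\tilde D_0$ be generated by the range projections of the words in these isometries.
Their weak closures are the two copies of $L^\infty(X)$.

The resulting unitary $T$ is decomposable over $X\times X$.
Multiply it by partial isometries in $L^\infty(X)\vt N\otimes I$ and $I\otimes N'\vt L^\infty(X)$ which carry $TeT^*$ to $f$ and $Te'T^*$ to $f'$.
We obtain a measurable field of unitaries $T(x,y):L^2(P)\to ff'H$ which conjugates $S_g\otimes g^*\otimes I$ into $\B(L)\vt Q\otimes I$.
Multiplying that conjugate on the left by $S_g^*$ gives a decomposable operator with fibres $T(gx,y)g^*T(x,y)^*$.
So these fibres lie in $Q$ and do not depend on $y$.
The same reasoning applies on the right. Thus almost everywhere
\begin{equation}\label{E:cocycle}
 T(gx,y)=w_g(x)T(x,y)g \qand T(x,gy)=w'_g(y)T(x,y)R_g ,
\end{equation}
with unitaries $w_g(x)\in Q$ and $w'_g(y)\in Q'$.

\smallskip\noindent\emph{Ergodicity.}
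Write $\hat a\in L^2(P)$ for the vector given by $a\in P$.
Let $\omega(x,y)$ be the state on $Q'$ given by $T(x,y)\hat1$.
By \eqref{E:cocycle}, $\omega(gx,y)$ is the state given by $T(x,y)\hat g$, and $\omega(x,gy)$ is its conjugate by $w'_g(y)$. Set
\[
 a_n=\mathbb E\,\|\omega(x,y)-\omega(x',y)\| ,
\]
where $x$ and $x'$ share their first $n$ coordinates and are otherwise independent.
Since
\[
 \|\omega(gx,y)-\omega(gx',y)\|=\|\omega(x,gy)-\omega(x',gy)\|,
\]
we have $a_{n+1}=a_n$.
But $\omega$ is a bounded measurable function into the separable predual of $Q'$.
So it is an $L^1$ limit of functions of $y$ and finitely many coordinates of $x$, and $a_n\to0$.
Therefore $a_0=0$, and $\omega$ does not depend on $x$.

It follows that for almost every $(x,y)$, the unitary $T_0=T(x,y)$ has this property: the vectors $T_0\hat g$ for $g\in G$ all give the same state on $Q'$.
By symmetry they all give the same state on $Q$.
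By continuity, both statements hold for the vectors $T_0\hat u$ with $u$ any unitary in $P$.

\smallskip\noindent\emph{The isomorphism.}
Any two of these vectors are related by a partial isometry in $Q$, and also by one in $Q'$.
They span a dense subspace, so each is cyclic for $Q$ and for $Q'$.
Let $\xi=T_0\hat1$.
Then $T_0\hat a=\theta(a)\xi$ defines a unital linear map $\theta:P\to Q$ taking unitaries to unitaries.
Such a map is a Jordan $*$-homomorphism \cite{RD}.

Each $\theta(u)$ centralizes the faithful state given by $\xi$ on $Q$.
So $\theta(P)''$ is the range of an expectation on $Q$ preserving this state. As $\theta(P)\xi$ is dense, $\theta(P)''=Q$.
A Jordan $*$-homomorphism whose range generates a factor is multiplicative or anti-multiplicative \cite{Stormer}.
In the first case $T_0PT_0^*=Q$, and in the second $T_0P'T_0^*=Q$.

It remains to show that the set $Y$ of pairs $(x,y)$ of the second kind is null.
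Fix a non-scalar $b\in Q'$.
Let $F(x,y)=T(x,y)^*bT(x,y)$ on $Y$, and $F=0$ elsewhere.
Then $F$ takes values in $P$, and $F(gx,y)=g^*F(x,y)g$ by \eqref{E:cocycle}.
The numbers $\mathbb E\|F(x,y)-F(x',y)\|_2$, formed as above, are again constant in $n$ and tend to $0$.
So $F$ does not depend on $x$.
Hence it commutes with $G$, and is scalar almost everywhere. Thus $Y$ is null.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distance between nuclear C*-algebras}\label{S:nuc}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $A$ and $B$ are C*-algebras on $H$, and $C=\mathrm C^*(A,B)$.

\begin{lem}\label{L:nuclear}
Let $A$ be separable and nuclear. If $d(A,B)<1$, then so is $B$.
If $d(A,B)<1/\sqrt2$, then $\dcb(A,B)<1$.
\end{lem}

\begin{proof}
There is a separable subalgebra $B_0\subset B$ with $d(A,B_0)<1$.
By Lemma~\ref{L:bij}, an expectation of $C^{**}$ onto $A^{**}$ maps both $B_0^{**}$ and $B^{**}$ bijectively onto $A^{**}$. So $B=B_0$.
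Every cyclic representation of $B$ is contained in the restriction of a separable representation $\pi$ of $C$, and $\pi(B)''$ is injective by Theorem~\ref{T:inj}.
So $B^{**}$ is injective and $B$ is nuclear.

Now let $d(A,B)<\gamma=\sin\alpha$ with $\alpha<\frac\pi4$.
By the Hahn--Banach theorem, the distance from $x\in\bM_n(A)$ to $\bM_n(B)$ is the supremum of $\|p^\perp\pi(x)p\|$ over separable representations $\pi$ of $C$ and projections $p\in\pi(B)'$.
For a unitary $u\in\pi(A)''$ we have $\|upu^*-p\|\le\gamma$, so $\re(us_pu^*s_p)\ge\cos2\alpha$.
Averaging gives a self-adjoint contraction $r\in\pi(A)'$ with $\re(rs_p)\ge\cos2\alpha$.
Then $\|s_p-(\cos2\alpha)r\|\le\sin2\alpha$, and so $\|p^\perp\pi(x)p\|\le\|x\|\sin2\alpha$.
By symmetry, $\dcb(A,B)\le\sin2\alpha<1$.
\end{proof}

Write $A_\infty=\ell^\infty(A)/c_0(A)$, and $\K$ for the compact operators on $\ell^2$.
Let $D$ be separable and nuclear, and let $\rho$ be a representation of $D$ on $\ell^2$.
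A \emph{frame} in $\rho$ for a $*$-homomorphism $\phi=(\phi_k):D\to A_\infty$ is a sequence of columns $V_k\in\ell^2\otimes A$ such that $V_k^*V_k=I$ and
\[
 \|\rho(d)V_k-V_k\phi_k(d)\|\to0 \quad\text{for } d\in D .
\]
Say that $\phi:D\to A_\infty$ and $\psi:D\to B_\infty$ are \emph{linked} if they have frames $V_k$ and $W_k$ in a common $\rho$ with
$\limsup\|V_kV_k^*-W_kW_k^*\|\le\sin\frac\alpha2$.
Maps into $A$ or $B$ are regarded as constant sequences.

\begin{prop}\label{P:link}
Suppose that $\dcb(A,B)<\gamma$.
Every $*$-homomorphism $\phi:D\to A$ is linked to a $*$-homomorphism $\psi:D\to B$.
Any two homomorphisms into $B_\infty$ which are linked to $\phi$ are unitarily equivalent.
\end{prop}

\begin{proof}
A projection $p\in(\K\otimes A)_\infty$ lifts to projections in matrix algebras over $A$. So it has a partner $q\in(\K\otimes B)_\infty$.
If $p$ commutes with $\rho(D)$, we can arrange that $q$ does too.
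Indeed, the self-adjoint contractions $b=\sum\rho(x_i)s_q\rho(x_i)^*$ given by \eqref{E:diag} satisfy $\re(s_pb)\ge c$, and they almost commute with any given finite subset of $\rho(D)$.
A diagonal sequence commutes exactly, and Lemma~\ref{L:sign} applies.

For uniqueness, let $\phi$ be linked to $\psi^i$ by frames $V^i,W^i$ in $\rho_i$, for $i=1,2$. Work in $\rho=\rho_1\oplus\rho_2$.
The projections $V^iV^{i*}$ are orthogonal, and they are equivalent by $V^2V^{1*}$, which commutes with $\rho(D)$.
So they are homotopic through projections in $(\K\otimes A)_\infty$ commuting with $\rho(D)$.
By Lemma~\ref{L:path}, there is a partial isometry $u\in(\K\otimes B)_\infty$ from $W^1W^{1*}$ to $W^2W^{2*}$ commuting with $\rho(D)$.
Then $W^{2*}uW^1$ is a unitary in $B_\infty$ carrying $\psi^1$ to $\psi^2$.

For existence, approximate $\phi$ pointwise by unital completely positive maps factoring through matrix algebras.
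By the theorems of Stinespring and Choi, these have the form $V_k^*\rho_k(\cdot)V_k$, with $\rho_k$ a representation on $\ell^2$ and $V_k\in\ell^2\otimes A$.
As $\phi$ is multiplicative, $(V_k)$ is a frame for $\phi$ in $\rho=\bigoplus\rho_k$.
Let $q$ be a partner of $p=(V_kV_k^*)$ commuting with $\rho(D)$.

Both $p$ and $e_{11}\otimes I$ are equivalent and orthogonal to $(e_{m_km_k}\otimes I)_k$ when $m_k$ grows quickly. So they are homotopic in $(\K\otimes A)_\infty$.
By Lemma~\ref{L:path}, $q$ is equivalent to $e_{11}\otimes I$ in $(\K\otimes B)_\infty$.
Thus $q=(W_kW_k^*)$ for isometries $W_k\in\ell^2\otimes B$.
The maps $\psi_k=W_k^*\rho(\cdot)W_k$ define a homomorphism into $B_\infty$ linked to $\phi$.

Every subsequence of $(\psi_k)$ is also linked to $\phi$, so any two subsequences are unitarily equivalent.
Hence for each finite $F\subset D$ and $\ep>0$, and all large $k$ and $l$, some unitary of $B$ conjugates $\psi_k$ to within $\ep$ of $\psi_l$ on $F$.
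So we can choose a subsequence and unitaries $u_j\in B$ such that $\Ad u_j\circ\psi_{k_j}$ converges pointwise.
The limit $\psi$ is linked to $\phi$ by the frames $V_{k_j}$ and $W_{k_j}u_j^*$.
\end{proof}

The next lemma converts an isomorphism into a unitary equivalence.

\begin{lem}\label{L:spatial}
Let $A$ and $B$ be separable weakly dense subalgebras of a von Neumann algebra $N\subset\B(H)$.
Suppose that some isomorphism $\theta:A\to B$ is a pointwise norm limit of maps $\Ad u$ with $u\in N$ unitary.
Then $uAu^*=B$ for a unitary $u\in N$.
\end{lem}

\begin{proof}
For a normal state $\omega$, write $\|x\|_\omega^2=\omega(x^*x+xx^*)$.
We claim that for each $\ep>0$ there is a $\delta>0$ with the following property.
If $F\subset b_1(B)$ is finite, $w\in N$ is a unitary with $\|[w,b]\|<\delta$ on $F$, and $\omega$ is any normal state, then there is a unitary $v\in B$ with $\|[v,b]\|<\ep$ on $F$ and $\|v-w\|_\omega<\ep$.

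Fix $m>8/\ep^2$ disjoint arcs of the circle. Fix continuous real functions $g_j$ with $e^{ig_j(\zeta)}=\zeta$ off the $j$th arc.
One arc has mass at most $1/m$ for the spectral measure of $w$ in $\omega$.
For that arc, $h=g_j(w)$ satisfies $\|e^{ih}-w\|_\omega<\ep$.
If $\delta$ is small, then $\|[h,b]\|\le\ep/2$ on $F$.
Regard $N$ as a summand of $B^{**}$, and apply Goldstine's theorem to the graph of $x\mapsto([x,b])_{b\in F}$, with suitably weighted coordinates.
After taking convex combinations, $h$ is the strong limit of a bounded net of self-adjoint $x\in B$ with $\|[x,b]\|\le\ep/2$ on $F$.
A suitable $v=e^{ix}$ proves the claim. The same $\delta$ works for $A$.

Let $\delta_n$ be a decreasing sequence of such constants for $\ep=2^{-n}$.
Fix a faithful normal state $\omega$, and dense sequences $a_j$ in $b_1(A)$ and $b_j$ in $b_1(B)$.
We construct isomorphisms $\theta_n$ satisfying the hypothesis, unitaries $u_n\in N$, and finite sets $F_n\subset b_1(A)$, such that $\Ad u_n$ is within $\delta_n/2$ of $\theta_n$ on $F_n$.
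Begin with $(\theta,I,\emptyset)$.

For $n$ odd, let $F_{n+1}=F_n\cup\{a_1,\dots,a_n\}$.
Choose $u'$ with $\Ad u'$ within $\delta_{n+1}/2$ of $\theta_n$ on $F_{n+1}$.
Apply the claim to $w=u_nu'^*$, the set $\theta_n(F_n)$, and the mean of $\omega$ and $\omega\circ\Ad u'^*$.
Put $u_{n+1}=vu'$ and $\theta_{n+1}=\Ad v\circ\theta_n$.
For $n$ even, do the same to $(\theta_n^{-1},u_n^*,\theta_n(F_n))$, interchanging $A$ and $B$.

At each step $\|u_{n+1}-u_n\|_\omega<2^{1-n}$.
Also $\theta_n$ changes by less than $2^{-n}$ on $F_n$, and $\theta_n^{-1}$ changes by less than $2^{-n}$ on $\theta_n(F_n)$.
For $n>j+1$, $a_j$ is within $2^{1-n}$ of $F_n$, and $b_j$ is within $2^{1-n}$ of $\theta_n(F_n)$.
So $\theta_n$ and $\theta_n^{-1}$ converge pointwise to mutually inverse isomorphisms.
The $u_n$ converge $*$-strongly to a unitary which implements $\lim\theta_n$.
\end{proof}

\begin{thm}\label{T:nuc}
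Let $A$ and $B$ be unital C*-algebras on a separable Hilbert space, with $A$ separable and nuclear.
If $\dcb(A,B)<1$, and in particular if $d(A,B)<1/\sqrt2$, then $A$ and $B$ are unitarily equivalent.
\end{thm}

\begin{proof}
By Lemma~\ref{L:nuclear}, $B$ is separable and nuclear, and we can choose $\gamma>\dcb(A,B)$.
Let $\psi:A\to B$ be linked to $\id_A$, and let $\phi:B\to A$ be linked to $\id_B$.
Composing the second link with $\psi$ shows that $\phi\psi$ is linked to $\psi$.
By uniqueness, with $A$ and $B$ interchanged, $\phi\psi$ is approximately unitarily equivalent to $\id_A$.
Likewise $\psi\phi$ is approximately unitarily equivalent to $\id_B$.
By Elliott's intertwining theorem \cite[Corollary 2.3.4]{Ror}, $\psi$ is approximately unitarily equivalent to an isomorphism of $A$ onto $B$.

Apply Proposition~\ref{P:main} to $M=A''$ and $N=B''$ with $y=z=I$, and keep the notation of its proof.
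We have an isomorphism $\theta=\Ad v$ of $M$ onto $N$.
The projections $p=J_0J_0^*\in\pi(N)'$ and $q=q_0=J_1J_1^*\in\pi(M)'$ are partners.
Let $V_k,W_k$ be frames linking $\id_A$ and $\psi$.
Define isometries from $H$ into $\ell^2\otimes\hat H$ by $X_k=\pi(V_k)J_1$ and $Y_k=\pi(W_k)J_0$. Then
\[
 X_kX_k^*=\pi(V_kV_k^*)(I\otimes q) \qand Y_kY_k^*=\pi(W_kW_k^*)(I\otimes p).
\]
By Lemma~\ref{L:product}, with a slightly larger $\alpha$, the operators $Z_k=Y_k^*X_k$ have uniformly bounded inverses for large $k$.
They commute with $N'$, so they lie in $N$.
The frame identities give $\|Z_k\theta(a)-\psi(a)Z_k\|\to0$ for $a\in A$.
Taking unitary parts shows that $\theta|_A$ and $\psi$ are approximately unitarily equivalent in $N$.
Now Lemma~\ref{L:spatial} applies to $vAv^*$ and $B$.
\end{proof}

\begin{rem}
The proof of Proposition~\ref{P:link} only uses approximation of $A$ by $B$.
Also linked maps have the same kernel, since $(W_k^*V_k)$ is an invertible intertwiner in $C_\infty$.
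So a separable nuclear $A$ embeds in any C*-algebra $B$ such that $\dist(x,\bM_n(B))\le\gamma\|x\|$ for all $n$ and $x\in\bM_n(A)$, with $\gamma<1$.
For small $\gamma$, this is due to Hirshberg, Kirchberg and White \cite{HKW}.
\end{rem}

\begin{rem}
Arbitrarily close C*-algebras can fail to be unitarily equivalent if either separability \cite{CC} or nuclearity \cite{OA2} is dropped.
We do not know whether $d<1$ suffices in Theorems~\ref{T:II} and~\ref{T:nuc}.
Nor do we know whether Theorem~\ref{T:II} holds for non-injective factors of type III.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
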